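\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bP}{\mathbb P}
\newcommand{\bfA}{\mathbf A}\newcommand{\bfB}{\mathbf B}\newcommand{\bfC}{\mathbf C}\newcommand{\bfD}{\mathbf D}\newcommand{\bfE}{\mathbf E}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\heading}[1]{\vspace{3mm}\noindent\textbf{#1}\par\nopagebreak}

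\title[Few Positive Lyapunov Exponents]{Invariant Subvarieties with Few Positive Lyapunov Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\thispagestyle{empty}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The bundle of holomorphic one-forms over the moduli space of genus $g$ Riemann surfaces is divided into strata, each of which carries an action of $\mathrm{GL}^+(2,\bR)$. By Eskin-Mirzakhani \cite{EM}, Eskin-Mirzakhani-Mohammadi \cite{EMM} and Filip \cite{Fi1}, orbit closures are algebraic varieties, defined by linear equations in period coordinates and equipped with natural ergodic measures. They are called \emph{invariant subvarieties}.

Transporting $H^1(X,\bR)$ along Teichm\"uller geodesics defines the Kontsevich-Zorich cocycle. Its $2g$ Lyapunov exponents are symmetric about zero. We study how few of them can be positive.

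\heading{Positive Exponents and Rank}

The tangent space of an invariant subvariety $\cM$ projects to a symplectic subspace $U$ of absolute cohomology \cite{AEM}. Half the dimension of $U$ is the \emph{rank} of $\cM$, and the dimension of the kernel of the projection is its \emph{rel}.

\begin{defn}
Let $k(\cM)$ be the number of positive exponents of $\cM$ and set $z(\cM):=g-k(\cM)$, so that $2z(\cM)$ exponents vanish. Say that $\cM$ is \emph{standard} if it is a component of a stratum or a \emph{quadratic double}, i.e.\ the locus of holonomy double covers of a component of a stratum of quadratic differentials.
\end{defn}

If $\cM$ has rank $r$, then $r\le k(\cM)\le g$. Apisa \cite[Theorem 1.8]{Ap} classified the extreme case: $k(\cM)=r$ only if $\cM$ is \emph{full rank} ($g=r$), the Eierlegende-Wollmilchsau, or the Ornithorynque. The last two have rank one. Our main theorem extends his classification from $k(\cM)=r$ to the whole range $k(\cM)\le 2r-2$.

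\begin{thm}\label{T:main}
Let $\cM$ be an invariant subvariety of rank $r$ without marked points. If $\cM$ has at most $2r-2$ positive Lyapunov exponents, then it is standard.
\end{thm}

\begin{rem}
Apisa-Wright \cite{AWHigh} proved that $\cM$ is standard if it has \emph{high rank}, i.e.\ $g\le 2r-2$. Theorem \ref{T:main} says that the genus can be replaced here by the number of positive exponents. The bound is optimal. Unramified double covers of the principal stratum in genus $r\ge 3$ have genus $2r-1$ and are not standard.
\end{rem}

\heading{Vanishing Exponents}

Standard subvarieties have no zero exponents, by Forni \cite{F} and Trevi\~no \cite{Tr}. The first claim below therefore follows from Theorem \ref{T:main}.

\begin{thm}\label{T:zero}
If an invariant subvariety of genus $g$ and rank $r$ has a zero Lyapunov exponent, then it has at most $2g-4r+2$ of them. This bound is attained for every odd $r$. For every even $r$ there is an example with $2g-4r>0$ zero exponents.
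\end{thm}

For $r\ge2$, the bound that follows from \cite{Ap} is $2g-2r-2$. The extremal examples are the curves $y^4=f(x)$ with $f$ squarefree of degree $2r+2$. For $r=1$ they form the Eierlegende-Wollmilchsau.

Recall that $\cM$ has \emph{minimal homological dimension} if the core curves of the horizontal cylinders never span more than $r$ dimensions in homology. For these subvarieties Forni's criterion \cite{FCrit} supplies only $r$ positive exponents. We find at least $2r-1$, and we identify the case of equality.

\begin{thm}\label{T:MHD}
Suppose that $\cM$ has minimal homological dimension and rank $r\ge2$, and is not full rank. Then $k(\cM)\ge 2r$, unless $r$ is odd and the underlying curves are $y^4=f(x)$ with $f$ squarefree of degree $2r+2$. In that case $k(\cM)=2r-1$.
\end{thm}

\heading{Monodromy}

Let $W$ be the symplectic complement of $U$. Apisa showed that the monodromy of $W$ is noncompact, apart from the three exceptions above. Together with Filip's theorem \cite{FiZero}, Theorem \ref{T:main} quantifies this.

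\begin{cor}
If $\cM$ has rank $r$ and is not standard, then a maximal split torus in the Zariski closure of the monodromy has at least $2r-2$ nonzero weights on $W$, counted with multiplicity.
\end{cor}

\heading{Context}

Filip \cite{FiZero} proved that monodromy determines the number of zero exponents. Examples from cyclic covers appear in Forni-Matheus-Zorich \cite{FMZ}, McMullen \cite{McM} and Apisa-Wright \cite{AWGem}, and our extremal examples are among those of \cite{AWGem}. The rank one subvarieties with $k(\cM)=1$ were classified by M\"oller \cite{Mo} and Aulicino-Norton \cite{AN}.

We use that classification, Apisa's classification in minimal homological dimension, and the theorems of \cite{AWGem,AWHigh}. We do not reprove any of them. We also borrow several ideas. The degeneration in Section \ref{S:norel} is a version of the double degeneration of Apisa-Wright and Mirzakhani \cite{AWHigh}, and the use of a non-geminal set of cylinders as a certificate comes from the same paper. Overcollapsing is used as in \cite{Ap}. Intersections of Hodge subspaces appear in \cite{FiZero}. Section \ref{S:covers} is in the spirit of Landesman-Litt \cite{LL}, who bound derivatives of period maps using vector bundles on the base of a cover.

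The main difficulty is that degenerations control the genus but not the zero exponents. These can disappear into the collapsed subsurface, or be shared between two components of the limit.

We do not classify the case $k(\cM)=2r-1$, which would include the Almost High Rank Conjecture of \cite{AWHigh}. In particular, we leave open whether $2g-4r$ is the true maximum in Theorem \ref{T:zero} for even $r\ge 2$.

\section{Preliminaries on cylinders and the boundary}

We follow the terminology of \cite[Section 2]{Ap}. Invariant subvarieties are treated as immersed manifolds, after passing to a finite cover on which zeros and components are labelled. The \emph{period} of a relative cycle is the functional it defines on $T\cM$. Cycles with proportional periods are \emph{$\cM$-parallel}.

A \emph{class} is a maximal set of $\cM$-parallel cylinders. It is \emph{homologous} if its core curves are pairwise homologous. A boundary component of a cylinder is \emph{simple} if it is a single saddle connection. For a set of cylinders $\bfC$ we write $\sigma_\bfC=\sum h_C\gamma_C^*$, where $h_C$ is the height and $\gamma_C^*$ is dual to the core curve.

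\begin{thm}\label{T:cyl}
Let $\bfC$ be a horizontal class on $X\in\cM$.
\begin{enumerate}
\item\label{I:twist} The vector $\sigma_\bfC$ is tangent to $\cM$ \cite{Wcyl}. Any tangent combination of the $\gamma_C^*$ is a multiple of $\sigma_\bfC$ in absolute cohomology \cite[Theorem 1.5]{MW1}. If one cylinder of another class is disjoint from $\bfC$, then all of them are \cite[Proposition 3.2]{NW}.
\item\label{I:stable} One can deform $X$, keeping $\bfC$ horizontal, to a horizontally periodic surface with at least $\mathrm{rank}(\cM)$ horizontal classes, on which every rel vector is a combination of duals of horizontal core curves \cite[Lemma 2.7]{Ap}.
\item\label{I:rigid} Suppose that $\cM$ has no rel. The moduli in $\bfC$ are commensurable. As long as these cylinders persist, they form a whole class and have constant ratios of heights and of circumferences. The ratios also stay constant in iterated boundary components consisting of connected surfaces. If another horizontal class shares a saddle connection with one cylinder of $\bfC$, then it does so with each of them \cite[Lemmas 4.2--4.4, Proposition 4.12]{Ap}.
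\end{enumerate}
\end{thm}

Suppose that a horizontal class $\bfD$ does not cover $X$ and has no vertical saddle connection in its closure. Then the deformation that shrinks its heights can be continued slightly past height zero. This is called \emph{overcollapsing}; see \cite[Lemma 4.4]{Ap}. It affects only $\overline\bfD$ and what borders it. If a saddle connection $s$ separates $\bfD$ from another cylinder, then after shearing $\bfD$ we can arrange that a zero crosses $s$, and that cylinder loses height at a positive rate.

\begin{thm}\label{T:boundary}
The following hold in the Mirzakhani-Wright partial compactification.
\begin{enumerate}
\item\label{I:tangent} The tangent space of a boundary component is the subspace of $T\cM$ that annihilates the vanishing cycles. Perturbing a degeneration by this subspace moves its limit through an open set \cite{MW1,CW}. The symplectic pairings agree \cite[Lemma 3.6]{AWHigh}.
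\item\label{I:prime} A boundary component is a product of prime subvarieties. In a prime subvariety the absolute periods of each component locally determine those of the others, and all components have the same rank \cite{CW}; see \cite[Theorems 3.2 and 3.3]{AWHigh}.
\item\label{I:facet} Let $\bfC$ be a generic horizontal class that does not cover $X$. The heights obtainable by cylinder deformations of $\bfC$ in $\cM$ form a polyhedral cone. The set $\bfB$ of cylinders whose heights vanish on a given facet has locally constant ratios of heights. Shear $\bfC$ so that $\overline\bfB$ contains a vertical saddle connection, and move the heights to an interior point of the facet. The limit lies in a prime boundary component of codimension one, and the cylinders of $\bfC-\bfB$ are generic on it. The rank is unchanged if some rel vector is nonzero on a cross curve of $\bfC$, and drops by one otherwise \cite[Proposition 4.20, Lemma 9.1]{AWHigh}, \cite[Theorem 2.13]{Ap}.
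\end{enumerate}
\end{thm}

We call the operation in \eqref{I:facet} \emph{collapsing $\bfB$}.

A cylinder $C$ is \emph{free} if $\gamma_C^*\in T\cM$. It is \emph{nested} if it lies in the closure of a cylinder that it crosses exactly once. A set of $\cM$-parallel cylinders is \emph{bad} if it has at least three elements or has two non-isometric elements. A subvariety with no rel is \emph{geminal} if it has no bad set. A \emph{hyperelliptic locus} is the quadratic double of a genus zero stratum.

\begin{thm}\label{T:known}
Let $\cM$ have rank $r\ge2$ and no marked points.
\begin{enumerate}
\item\label{I:high} If $\cM$ has high rank, then it is standard \cite[Theorem 1.1]{AWHigh}. Suppose that marked points are added to such an $\cM$. If $\cM$ is a non-hyperelliptic component of a stratum, then they are free. Otherwise they are free points, pairs exchanged by the holonomy involution, and fixed points of that involution, with no further constraints \cite{ApMark,AWMark}; see the proof of \cite[Theorem 2.8]{AWHigh}.
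\item\label{I:geminal} If $\cM$ is geminal, then it is standard, a full locus of double covers of a component of a stratum, or a full locus of covers of a hyperelliptic locus \cite[Theorem 1.1]{AWGem}.
\item\label{I:nested} If $\cM$ has no rel and one of its surfaces has a nested free cylinder, then it is standard \cite[Theorem 7.2]{AWHigh}.
\item\label{I:MHD} $\cM$ has minimal homological dimension if and only if all classes are homologous. In that case it is full rank, or a full locus of covers of a hyperelliptic locus branched over all but at most one of the regular Weierstrass points \cite[Theorems 1.5 and 1.7, Corollary 6.13]{Ap}. A full rank subvariety is a component of a stratum or a hyperelliptic locus \cite{MW2}.
\end{enumerate}
\end{thm}

A genus zero differential with $2r+2$ singularities of odd order has at least $r+3$ poles, because its orders sum to $-4$. So the surfaces in a hyperelliptic locus of genus $r$ have at least $r+3$ regular Weierstrass points.

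\section{Exponents and holomorphic one-forms}

A path in $\cM$ from $X$ to $X'$ identifies their cohomology groups. Given such a path, set
\[ I(X,X'):=H^{1,0}(X)\cap H^{1,0}(X'). \]
Let $G$ be the identity component of the Zariski closure of the monodromy, which is semisimple. We use the following results of Filip \cite[Theorem 1.1 and Section 1.2]{FiZero}. The zero weight space of a maximal split torus of $G$ has dimension $2z(\cM)$. No zero exponents occur in $U$ or its Galois conjugates.

Let $*_X$ be the Hodge star. The operator $*_X^{-1}*_{X'}$ is symplectic and positive, and it expresses the Hodge inner product of $X'$ in terms of that of $X$. Its fixed space is $I(X,X')\oplus\overline{I(X,X')}$. Since its eigenvalues come in reciprocal pairs,
\begin{equation}\label{E:contract}
\dim I(X,X')\le g-\dim E\quad\text{if }\|\cdot\|_{X'}<\|\cdot\|_X\text{ on }E-\{0\},
\end{equation}
for any real subspace $E$.

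\begin{prop}\label{P:common}
\begin{enumerate}
\item\label{I:lower} Let $E$ be a $G$-invariant subspace with no zero weights. For any $X,X'$, the elements of $I(X,X')$ that are symplectically orthogonal to $E$ form a space of dimension at least $z(\cM)$.
\item\label{I:generic} We have $\dim I(X,X')=z(\cM)$ for an open dense set of pairs.
\end{enumerate}
\end{prop}
\begin{proof}
By the theorem of the fixed part \cite{De71}, $*_X$ and $*_{X'}$ preserve the $G$-invariant tensors and agree on them. So $*_X$ normalizes $G$, and $*_X^{-1}*_{X'}=\exp P$ for some $P\in\mathrm{Lie}(G)$ that is symmetric for the Hodge inner product of $X$. Choose a maximal abelian space of symmetric elements containing $P$. It is the Lie algebra of a maximal split torus, so its common kernel $V_0$ has dimension $2z(\cM)$ and is orthogonal to $E$. Symmetric elements anticommute with $*_X$, so $V_0$ is $*_X$-invariant. Since $*_X=*_{X'}$ on $V_0$, its $(1,0)$ part lies in $I(X,X')$.

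For \eqref{I:generic}, Oseledets' theorem shows that, for almost every $X$ and large $T$, the flow $g_T$ strictly contracts a subspace of dimension $k(\cM)$. So $\dim I(X,g_TX)\le z(\cM)$ by \eqref{E:contract}. Finally, $I(X,X')$ is the kernel of the difference of the period matrices, and this difference is holomorphic in the pair.
\end{proof}

\begin{lem}\label{L:transvection}
Suppose that $\cM$ has no rel and that the core curves of a class $\bfC$ span two dimensions in homology. Then their duals lie in a $G$-invariant subspace with no zero weights.
\end{lem}
\begin{proof}
By Theorem \ref{T:cyl} \eqref{I:rigid}, a multitwist in $\bfC$ belongs to the monodromy. The image of its logarithm $N$ is the span of the duals of the core curves. As $N$ has rank one on $U$, it has rank one on $W$. So it is nonzero on exactly one irreducible summand $E$ of $W$, and $E$ is symplectic and contains $N(W)$.

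The ideal generated by $N|_E$ acts isotypically on $E$. It acts irreducibly because $N|_E$ has rank one. An irreducible symplectic Lie algebra generated by transvections is the full symplectic algebra \cite[Lemme 5.11]{De74}. Hence $U\oplus E$ has no zero weights.
\end{proof}

Say that Riemann surfaces $X_n$ \emph{converge to $Y$ away from a finite set $P$} if each compact subset of $Y-P$ embeds in $X_n$ for large $n$, with dilatation tending to one and compatibly with fixed markings. We allow $Y$ to be disconnected.

\begin{lem}\label{L:semi}
Suppose that $X_n\to Y$ and $X_n'\to Y'$ away from $P$, and that $\|\cdot\|_{Y'}<\|\cdot\|_Y$ on a subspace $E\subseteq H^1(Y,\bR)$. Consider a multicurve consisting of the small loops about $P$ and possibly of further curves outside $Y-P$, whose extremal lengths on $X_n'$ tend to zero. Let $S$ be the span of their duals. Then for large $m$, and for $n$ large in terms of $m$,
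\[ \dim I(X_m,X_n')\le g-\dim E-\dim S. \]
\end{lem}
\begin{proof}
Lift each $e\in H^1(Y,\bR)$ linearly to a class $\tilde e$ with compact support in $Y-P$. The lift is unique modulo $S$, and it is orthogonal to $S$. Near $P$ a harmonic form is $dh$ with $h(P)=0$, and cutting off $h$ on a small disc changes its norm arbitrarily little. Also, the square of the Hodge norm of a curve is at most its extremal length. Therefore, for $s\in S$,
\[ \limsup_n\|\tilde e+s\|_{X_n'}\le\|e\|_{Y'}. \]
Pairing with the cut-off of $*_Ye$ gives $\|\tilde e+s\|_{X_m}\ge(1-\epsilon)\|e\|_Y$ for large $m$, uniformly in $e$ and $s$. Fix such an $m$, with $\epsilon$ small. By compactness, $\|\cdot\|_{X_n'}<\|\cdot\|_{X_m}$ on $\tilde E\oplus S$ for large $n$. Now apply \eqref{E:contract}.
\end{proof}

For a subvariety $\cN$ of disconnected surfaces, define $k(\cN)$ by summing over the components. Suppose that a path in $\cM$ converges to $Y\in\cN$, where each component of $Y$ is Oseledets generic. Take $Y'=g_TY$. Lemma \ref{L:semi} and Proposition \ref{P:common} give
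\begin{equation}\label{E:semi}
k(\cM)\ge k(\cN)+\dim S.
\end{equation}
By Theorem \ref{T:boundary} \eqref{I:tangent}, genericity can be arranged by a perturbation. Note that $\dim S$ is the first Betti number of the dual graph of the multicurve. So if $Y$ is connected and the collapsed subsurface is planar, then $z(\cM)\le z(\cN)$.

\section{Covers of hyperelliptic loci}\label{S:covers}

\begin{prop}\label{P:covers}
Let $\cM$ be a full locus of covers of degree $d\ge2$ of a hyperelliptic locus of genus $r\ge2$. Then $k(\cM)\ge2r-1$. Suppose that equality holds and that the covers are branched over at least $r+2$ Weierstrass points. Then $r$ is odd and the curves are $\phi^4=f(x)$, with $f$ squarefree of degree $2r+2$.
\end{prop}

\begin{proof}
Write the cover as $X\to Y$, where $Y$ is $y^2=f(x)$. Let $\pi:X\to\bP^1$ be the composite, and choose $x$ so that $\infty$ is not a branch point. Set $v=d-1$. The sections of $\pi_*\cO_X$ with zero trace to $Y$ form a bundle $\bigoplus_{i=1}^{2v}\cO(-b_i)$, with $1\le b_1\le\dots\le b_{2v}$.

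Let $\phi_i$ be the corresponding generators, so that $\phi_i$ has poles of order at most $b_i$ over $\infty$ and no others. Let $V$ be their span over $\bC(x)$, and let $\Tr$ be the trace to $\bC(x)$. The form $\Tr(\phi\psi)$ is nondegenerate on $V$. If $\phi_i^*$ is the dual basis, then
\[ W^{1,0}=\Big\{\sum P_i(x)\phi_i^*\,dx:\ \deg P_i\le b_i-2\Big\}. \]
Let $L_N$ be the span of the $\phi_i$ with $b_i\le N$. Write $m_N=\dim L_N$ and $i_N=\dim(L_N\cap L_N^\perp)$. The rank of the trace form on $L_N^\perp$ is $\rho_N:=2v-m_N-i_N$.

\emph{Step 1: $k(\cM)\ge r+\sum_{N\ge1}\rho_N$.} By Theorem \ref{T:known} \eqref{I:high}, the branch points of $\pi$ move freely. A tangent vector $\xi$ to their moduli space is a functional on quadratic differentials with simple poles. The derivative of the period matrix along $\xi$ is $B_\xi(\alpha,\beta)=\xi(\pi_*(\alpha\beta))$. Let $X'$ tend to $X$ in the direction $\xi$ and apply Proposition \ref{P:common} \eqref{I:lower} with $E=U$. This shows that the kernel of $B_\xi$ on $W^{1,0}$ has dimension at least $z(\cM)$. Hence $k(\cM)\ge r+\mathrm{rank}(B_\xi|_W)$.

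Choose general points $x_1,x_2,\dots$, and let $B_N$ be the form given by evaluation at $x_N$. Let $H_N\subseteq W^{1,0}$ consist of the forms vanishing over $x_1,\dots,x_{N-1}$. The values of $H_N$ over $x_N$ are spanned by the $\phi_i^*$ with $b_i>N$. So $B_N$ has rank $\rho_N$ on $H_N$, and its kernel contains $H_{N+1}$. For any symmetric form $B'$ and small $\epsilon\neq0$, the rank of $B_N+\epsilon B'$ on $H_N$ is then at least $\rho_N+\mathrm{rank}(B'|_{H_{N+1}})$. By descending induction, some combination of the $B_N$ has rank at least $\sum\rho_N$.

\emph{Step 2: $\sum\rho_N\ge r-1$.} A function on $Y$ with poles of order at most $r$ over $\infty$, and no others, is a polynomial in $x$. So $\Tr(y\phi_i\phi_j)=0$ when $b_i+b_j\le r$. The form $\Tr(y\phi\psi)$ is nondegenerate on $V$, and therefore $b_v+b_{v+1}\ge r+1$. Put $b=b_v$.

If $N<b$, then $m_N\le v-1$ and $\rho_N\ge2$. If $b\le N\le r-b$, then $L:=L_N$ has dimension $v$ and $L^\perp=yL$. We claim that $L\ne yL$, so that $\rho_N\ge1$. Otherwise $L$ defines a subbundle of rank $v/2$ in the pushforward of $\cO_X$ to $Y$. Its degree is at most zero, since its pullback to a Galois closure embeds in a trivial bundle. Riemann-Roch then gives $b_1+\dots+b_v\ge v(r+1)/2$, which contradicts $2b\le r$. Hence
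\begin{equation}\label{E:rho}
\sum\rho_N\ge 2(b-1)+\max(0,r+1-2b)\ge r-1 .
\end{equation}

\emph{Step 3: equality.} Suppose that equality holds, so that $2b\le r+1$. The ramification hypothesis gives $g\ge d(r-1)+2+r/2$.

Let $d=2$. If $\Tr(\phi_1^2)\ne0$, then $\sum\rho_N=b_1+b_2-2=g-r>r-1$, which is impossible. So $\phi_1^2=q(x)y$, with $\deg q\le 2b-r-1$. Thus $2b=r+1$ and $q$ is constant, as desired.

Let $d\ge3$. Equality in \eqref{E:rho} leaves two possibilities. Either $b=1$, $m_1=v$ and $i_1=v-1$; or $b\ge2$, $r\ge3$ and $m_1=i_1=v-1$. Let $e$ be the degree over $\bC(x)$ of the field generated by $L_1$. The trace form of this field is nondegenerate, while on $L_1\oplus\bC(x)$ it has a radical of dimension $v-1$. So $e\ge m_1+v$. As $e$ divides $2d$, either $e=2d$, or $d=3$ and $m_1=1$.

Suppose that $(d,m_1)\ne(3,1)$. Then $\pi^*\cO(1)$ maps $X$ birationally to a nondegenerate curve of degree $2d$ in $\bP^{m_1+1}$. If $m_1=v$, Castelnuovo's bound gives $g\le d+1$, whereas $g\ge d+3$. If $m_1=v-1$, then $d\ge4$ and the bound gives $g\le d+5$, whereas $g\ge2d+4$. Both cases are impossible.

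Finally, suppose that $d=3$ and $m_1=1$, so that $r\ge3$. For $j\le3$, the trace of $\phi_1^j$ to $Y$ is a polynomial in $x$ of degree at most $j$. It vanishes for $j=1,2$. So $\phi_1^3$ is a polynomial of degree at most three, and $X\to Y$ is branched over at most three Weierstrass points. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:MHD} and of the examples in Theorem \ref{T:zero}]
Consider the curves $\phi^4=\prod_{i=1}^{2r+2}(x-z_i)^{a_i}$, with $a=(1,\dots,1)$ for odd $r$ and $a=(1,\dots,1,3)$ for even $r$. They have genus $3r$. As covers of the hyperelliptic component of $\cH(2r-2)$, they form an invariant subvariety of rank $r$.

One primitive eigenspace of the deck group has Hodge numbers $(\frac{3r+1}2,\frac{r-1}2)$ for odd $r$ and $(\frac{3r}2,\frac r2)$ for even $r$. Any two of its $(1,0)$ subspaces meet in dimension at least $r+1$ or $r$, respectively. By Proposition \ref{P:common} \eqref{I:generic}, $k\le 2r-1$ or $k\le2r$, respectively. Proposition \ref{P:covers} gives equality for $r\ge2$, and equality is clear for $r=1$. Theorem \ref{T:MHD} now follows from Theorem \ref{T:known} \eqref{I:MHD} and Proposition \ref{P:covers}.
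\end{proof}

\begin{cor}\label{C:leaf}
Let $\cN$ have minimal homological dimension and rank $r\ge1$, possibly with marked points, and suppose that it is not full rank. Then $k(\cN)\ge2r-1$. If equality holds and $P$ is a labelled zero or marked point, then there are $Y,Y'\in\cN$ such that $I(Y,Y')$ has dimension $z(\cN)$ and contains a form on $Y$ that is nonzero at $P$.
\end{cor}
\begin{proof}
Only the last claim needs proof. If $r=1$, then by \cite{Mo,AN} the curves are $y^n=x(x-1)(x-t)$ with $n=4$ or $6$. For a general pair $I(Y,Y')=W^{1,0}$. This space contains $dx/y^{n-1}$ and $x\,dx/y^{n-1}$, which have no common zero.

If $r\ge2$, the curves are $\phi^4=f(x)$. Take $\xi$ as in Step 1, using $\frac{r-1}2$ points $x_j$ different from $x(P)$. The kernel of $B_\xi$ on $W^{1,0}$ has dimension $z(\cN)=r+1$. It therefore consists of the forms $h(x)\prod(x-x_j)\,dx/\phi^3$ with $\deg h\le r$, and these do not all vanish at $P$. This kernel is the limit of $I(Y,Y')\cap W^{1,0}$ as $Y'\to Y$ in the direction $\xi$. Choose $Y'$ close to $Y$ in this way, and perturb the pair using Proposition \ref{P:common} \eqref{I:generic}.
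\end{proof}

\section{The case with rel}

We prove Theorem \ref{T:main} by induction on dimension.

\begin{ass}\label{A:IH}
$\cM$ has rank $r$, no marked points, and $k(\cM)\le2r-2$. Theorem \ref{T:main} holds for all subvarieties of smaller dimension.
\end{ass}

This forces $r\ge2$. It also forces $\cM$ to be defined over $\mathbb Q$, since a Galois conjugate of $U$ would contribute $r$ more positive exponents. Moreover, if $\cN$ is a subvariety of connected surfaces of smaller dimension, possibly with marked points, then
\begin{equation}\label{E:IH}
k(\cN)\ge 2\,\mathrm{rank}(\cN)-1,\quad\text{or $\cN$ has high rank and }z(\cN)=0 .
\end{equation}

\begin{lem}\label{L:highcyl}
Let $\cN$ have high rank, possibly with marked points. Let $\bfB$ be a set of generic $\cN$-parallel horizontal cylinders with locally constant ratios of heights.
\begin{enumerate}
\item\label{I:pair} $\bfB$ is one cylinder, or a pair $\{C,JC\}$ exchanged by the holonomy involution $J$.
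\item Each cylinder of $\bfB$ has a simple boundary component.
\item If the top of $C$ shares a saddle connection with the bottom of $JC\neq C$, then the bottom of $C$ and the top of $JC$ are simple.
\end{enumerate}
\end{lem}
\begin{proof}
In a stratum, generic cylinders are simple and free, and there is nothing to prove. Otherwise we use Theorem \ref{T:known} \eqref{I:high}. Let $Q$ be the quotient of the surface by $J$, and perturb so that all horizontal saddle connections on $Q$ are $\cN$-parallel.

If we mark the fixed points of $J$ and the $J$-images of the marked points, then each $J$-orbit of cylinders can be deformed independently. So distinct cylinders $C,C'\in\bfB$ satisfy $\overline C\cup J\overline C=\overline{C'}\cup J\overline{C'}$, and hence $C'=JC$. This proves \eqref{I:pair}.

Next, keep any subset of the marked points on $Q$. We claim that a horizontal cylinder on $Q$ borders at most three sides of saddle connections; compare Masur-Zorich \cite{MZ}. Suppose there are $e$ horizontal saddle connections, and cut along them. Their anti-invariant lifts span a line in relative homology. The relations among these lifts correspond to the components with trivial holonomy, so there are $e-1$ such components. Each of them borders at least two sides.

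Suppose there were no other component. The $e-1$ components are joined along $e$ saddle connections, so their horizontal foliations can be oriented consistently across all but two of these. Then $Q$ has at most four singularities of odd order. But their number is $4\,\mathrm{rank}(\cN)-2g+2\ge6$. So there is another component, and it borders at least one side. Of the $2e$ sides, at most $2e-2(e-2)-1=3$ remain for the cylinder. This proves the claim.

Suppose that the interior of $C$ contains no fixed point of $J$. Then $C$ maps isomorphically to a cylinder on $Q$, where we keep only the marked points coming from $\partial C$. The claim gives (2). It also gives (3), since in that situation the top of $C$ accounts for two sides. If the interior of $C$ contains a fixed point, cut $C$ along the leaf through that point. Each half maps to a cylinder that borders two sides along this leaf, so both boundary components of $C$ are simple.
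\end{proof}

\begin{prop}\label{P:rel}
If $\cM$ has rel, then it is standard.
\end{prop}
\begin{proof}
Consider a nonzero rel vector on a surface as in Theorem \ref{T:cyl} \eqref{I:stable}, and perturb so that the classes in its support become generic. If the support meets two classes, choose a facet for each. If it lies in one class, then the cone of heights of that class has dimension at least two, and we choose two of its facets. In both cases we obtain disjoint sets of cylinders $\bfA$ and $\bfB$, each of which can be collapsed without changing the rank.

Let $\cM_\bfA$ and $\cM_\bfB$ be the resulting boundary components. They are prime, so each component of their surfaces contributes at least $r$ positive exponents. By \eqref{E:semi} the surfaces are connected. By \eqref{E:IH}, both subvarieties have high rank and no zero exponents.

Since $\cM_\bfB$ has codimension one and rank $r$, some real rel vector is not tangent to it. This vector vanishes on the boundary saddle connections of $\bfB$ and is nonzero on its upward cross curves, always with the same sign. So $\overline\bfB$ contains no closed curve that crosses its cylinders only upwards. In particular, the subsurface that disappears when $\bfB$ is collapsed is a neighborhood of the zeros and of the graph $\Gamma$ of vertical saddle connections in $\overline\bfB$. Moreover, $\Gamma$ has no loops.

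The cylinders of $\bfB$ persist when $\bfA$ is collapsed, and Lemma \ref{L:highcyl} applies to them on $\cM_\bfA$. Collapsing $\bfA$ can only subdivide their boundary saddle connections. So the conclusions about simple boundaries also hold before $\bfA$ is collapsed.

If no cylinder of $\bfB$ borders another, then each contains at most one edge of $\Gamma$. Otherwise we may assume that the top of $C$ borders the bottom of $JC$, and there is no other adjacency. Then every edge starts on the bottom of $C$ or ends on the top of $JC$, and both of these are simple. In all cases $\Gamma$ has at most two edges, so its neighborhood is planar. Hence $z(\cM)\le z(\cM_\bfB)=0$. Thus $g\le 2r-2$, and Theorem \ref{T:known} \eqref{I:high} applies.
\end{proof}

\section{Shrinking a class of cylinders}\label{S:norel}

In this section $\cM$ satisfies Assumption \ref{A:IH} and has no rel.

\subsection{The degeneration}

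\begin{defn}
A \emph{configuration} is a surface $(X,\omega)\in\cM$ with a horizontal class $\bfC$, such that every horizontal saddle connection is $\cM$-parallel to $\bfC$. We write $K$ for the union of $\overline\bfC$, the horizontal saddle connections, and the zeros.
\end{defn}

Any class gives a configuration after a rotation and a small perturbation. Let $c$ and $e$ be the periods of a core curve and a cross curve of $\bfC$. Since ratios of heights are constant, every relative cycle in $K$ has its period in $A:=\mathrm{span}(c,e)$. In particular $K\ne X$.

\begin{lem}\label{L:dual}
\begin{enumerate}
\item There is a symplectically orthogonal splitting $T\cM=A^\vee\oplus\Ann(A)$ such that $A^\vee$ vanishes on all closed curves in $X-\overline\bfC$.
\item\label{I:avoid} A cylinder that is disjoint from $\bfC$ is disjoint from $K$.
\end{enumerate}
\end{lem}
\begin{proof}
Shear so that the cross curve is vertical, and collapse $\bfC$. The boundary component has tangent space $\Ann(e)$ and rank $r-1$, so it has a nonzero rel vector $u$. This vector vanishes on closed curves in $X-\overline\bfC$ and is orthogonal to $\Ann(e)$. Since $\sigma_\bfC\notin\Ann(e)$, it pairs nontrivially with $\sigma_\bfC$, which means that $u(c)\ne0$. Take $A^\vee=\mathrm{span}(u,\sigma_\bfC)$.

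For (2), let $\bfD$ be the class of the cylinder. It is not horizontal and is disjoint from $\bfC$. So $\sigma_\bfD$ vanishes on $c$, and therefore on every horizontal saddle connection. It would be nonzero on one that crossed $\bfD$.
\end{proof}

Let $w\in A^\vee$ be the vector that agrees with $\omega$ on $K$. Take a thin neighborhood of $K$, prolong the horizontal separatrices leaving it to rays, and widen the strips along them to half-planes. This produces a meromorphic differential $(Z,\zeta)$ containing $K$, possibly disconnected. It has one pole for each boundary curve $\delta$ of the neighborhood. The curve $\delta$ is homotopic both into $K$ and into $X-\overline\bfC$, so $\omega(\delta)=w(\delta)=0$. Thus $\zeta$ has no residues.

\begin{lem}\label{L:glue}
There is a boundary component $\cN$ with tangent space $\Ann(A)$ and the following properties. The components of its surfaces correspond to those of $X-K$. Their zeros and marked points, which we call \emph{nodes}, correspond to the poles of $\zeta$. For any path in $\cN$ ending at $Y$ and all small $t>0$, gluing $(Z,t\zeta)$ to $Y$ at the nodes gives a surface $X(Y,t)\in\cM$.
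\end{lem}
\begin{proof}
Represent $\Re w$ by a closed form that equals $\Re\omega$ near $K$. It equals $dF$ on $X-K$ for some function $F$. At each pole choose the primitive $z_\delta$ of $\zeta$ that is real on the rays and satisfies $\Re z_\delta=F$ near $K$.

Let $R=[-L,L]\times[-\epsilon,\epsilon]$, with $L$ large and then $\epsilon$ small. The subset of $Z$ obtained by deleting $\{z_\delta\notin R\}$ at each pole embeds in $X$, because the separatrices never meet a zero again. For $0<t\le1$, replace this subset by the one obtained from $(Z,t\zeta)$ by deleting $\{tz_\delta\notin R\}$. The two subsets have isometric collars.

This scales the periods inside $K$ by $t$. The period of an arc that leaves $K$ at $x$ and returns at $x'$ changes by $-(1-t)(F(x')-F(x))$. So the new surface has periods $\omega-(1-t)w$ and lies in $\cM$. As $t\to0$ it converges to the surface in which each end has been filled in by a cone. The vanishing cycles are those of $K$, so the boundary component has tangent space $\Ann(A)$. Performing the same gluing along a path $(Y_s,\eta_s)$ in $\cN$ gives periods $\eta_s+tw\in T\cM$.
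\end{proof}

Write $\cN=\prod\cN_p$ as a product of prime subvarieties, which we call \emph{factors}. Since $\Ann(A)$ is symplectic, the factors have no rel and their ranks $r_p$ sum to $r-1$. They are defined over $\mathbb Q$, so square-tiled surfaces are dense in them.

The \emph{region} $R_p$ of a factor is the union of the corresponding components of $X-K$. We have $T\cM=A^\vee\oplus\bigoplus T_p$, where $T_p=T\cN_p$ consists of duals of cycles in $R_p$. Let $T_p^*$ be the annihilator of the other summands. By Theorem \ref{T:boundary} \eqref{I:prime}, the periods of the closed curves in any one component of $R_p$ span $T_p^*$.

Call a factor \emph{bad} if one of its surfaces has a bad set of cylinders. Such a set gives a bad set on $X(Y,t)$ for small $t$. Conversely, a bad class in $R_p$ makes $\cN_p$ bad. Indeed, dilating that class changes neither $Z$ nor $\cN$, and once its cylinders are tall enough they survive the surgery in Lemma \ref{L:glue}.

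Cut $Z$ along the core curves of $\bfC$, and call the components \emph{pieces}. If the piece $Z_l$ has $n_l$ poles and $q_l$ boundary curves, set $\chi_l=n_l+q_l/2-1$. The residue theorem shows that $q_l\ne1$, so $\chi_l\ge0$. Let $m$ be the number of components of $Y$. We may stretch $\bfC$ as $t\to0$, so that its core curves are pinched together with the loops about the nodes. Then \eqref{E:semi} gives
\begin{equation}\label{E:count}
k(\cM)\ge\sum_pk(\cN_p)+\dim S,\qquad \dim S=\sum_l\chi_l-m+1 .
\end{equation}

\subsection{Merging factors}

A \emph{face} is a region or a boundary component of a cylinder of $\bfC$. Two faces are \emph{adjacent} if they lie on opposite sides of a saddle connection of $K$. A factor is \emph{isolated} if no sequence of adjacent faces joins its region to another region. In that case, after cutting $X$ along the core curves of $\bfC$, no component meets both its region and another one.

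\begin{lem}\label{L:merge}
Suppose that $\cN_a$ is not isolated. Then there is a deformation, along which $\bfC$ persists, to a configuration with a factor of rank greater than $r_a$. This factor is bad if $\cN_a$ is. Each isolated factor gives a different factor of the new configuration, which has the same rank and is bad if the original was.
\end{lem}
\begin{proof}
Let $R_a=F_0,\dots,F_\ell=R_b$ be a shortest sequence of adjacent faces ending at another region. We induct on $\ell$.

Choose $Y$ square-tiled, with a non-horizontal bad set in each bad factor. Then $X(Y,t)$ is horizontally periodic. Let $s$ be a saddle connection between $F_{\ell-1}$ and $R_b$, and let $\bfD$ be the horizontal class in $R_b$ that borders $s$. Overcollapse $\bfD$ so that a zero crosses $s$, and then perturb to a configuration. We use primes to denote its data.

Suppose that $p\ne b$ and that $R_p$ is not adjacent to $R_b$. The saddle connections bounding $R_p$ persist. The closed curves in $R_p$ still have periods spanning $T_p^*$, while the periods of closed curves outside $R_p$ vanish on $T_p$. So $R_p$ is again the region of a factor. It has the same rank, and it is bad if it was before. If it was isolated, it stays isolated, since none of the faces connected to it is affected.

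Suppose that $\ell\ge2$. By minimality, none of $F_0,\dots,F_{\ell-2}$ is adjacent to $R_b$, so these faces are unaffected. The boundary component $F_{\ell-1}$ has moved into its cylinder. The saddle connection that separated it from $F_{\ell-2}$ persists, and now borders a region other than $R_a$. Thus $\ell$ has decreased.

Suppose that $\ell=1$. The vertical and slope one cylinders in the factor $Y_a$ of $Y$ cover all but finitely many points. Let $\Omega\subset Y_a$ be the complement of small discs about these points. If $t$ and the deformation are small, then $\Omega$ is still covered by cylinders disjoint from $\bfC$. By Lemma \ref{L:dual} \eqref{I:avoid}, $\Omega$ misses $K'$. It therefore lies in a single region $R'$, and the corresponding space of periods contains $T_a^*$. Every cylinder that meets $\Omega$ and is disjoint from $\bfC$ lies in $R'$. This includes the bad set, if there is one, and the horizontal cylinder $E$ that the zero entered.

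Suppose that the rank has not increased. Then the period of a new cross curve of $E$ lies in $T_a^*+A'$. Choose $\lambda$ so that $\sigma_\bfD+\lambda\sigma_\bfC$ vanishes on $A'$. This vector also vanishes on $T_a^*$. However, $\sigma_\bfC$ does not change the height of $E$ and $\sigma_\bfD$ does. This is a contradiction.
\end{proof}

\subsection{Factors of full rank}

A piece with $q_l=0$ has the property that $\zeta$ is exact on it, because its closed curves are homotopic into both $K$ and $X-\overline\bfC$. Every piece contains a zero. It follows that
\begin{equation}\label{E:trivial}
\text{no piece has $q_l=0$ and a double pole as its only pole,}
\end{equation}
since a primitive of $\zeta$ would have degree one. Double poles are those attached at regular points of $Y$.

\begin{lem}\label{L:full}
Suppose that $\cM$ is not standard. Then no factor is $\cH(0)$. If a factor $\cN_p$ of connected surfaces is full rank and $r_p\ge2$, then $\sum\chi_l\ge r_p+1$, where the sum is over the pieces attached to that factor.
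\end{lem}
\begin{proof}
Suppose that some surface in $\cN_p$ consists of one free horizontal cylinder, and that a saddle connection on its boundary is crossed by a nested free cylinder. This saddle connection still appears on both the top and the bottom of the horizontal cylinder on $X(Y,t)$. So $X(Y,t)$ has a nested free cylinder, contradicting Theorem \ref{T:known} \eqref{I:nested}. Such a surface exists in $\cH(0)$ and in every component of a stratum \cite{KZ}.

So $\cN_p$ is a hyperelliptic locus. As it has no rel, all of its nodes are Weierstrass points. Given two poles of the genus zero quotient, we can build a one-cylinder surface in its stratum as follows. One boundary is a segment joining these poles. The other is a tree through the remaining singularities, in which a singularity of order $\kappa$ has valence $\kappa+2$. The stratum is connected even when the singularities are labelled.

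Suppose that three regular Weierstrass points are unmarked. Use two of them for the segment. The double cover is then a single free cylinder. The saddle connection through the third point is $J$-invariant, so it is crossed by a $J$-invariant, and hence free, nested cylinder. This has been excluded. Therefore at least $r_p+1$ regular Weierstrass points are nodes.

It now suffices to show that $\chi_l$ is at least the number of these nodes at which $Z_l$ is attached. This is clear unless $q_l=0$ and $Z_l$ is attached only at such nodes. In that case $Z_l$ has at least two poles, by \eqref{E:trivial}. As it is connected, some vertical line in $Z_l$ crosses $K$ and runs from the pole at a node $P$ to the pole at a different node $P'$. By the construction above, we may choose $Y$ with a vertical saddle connection from $P'$ to $P$. After shearing $Y$ by $O(t)$, the line closes up on $X(Y,t)$. We obtain a cylinder that is disjoint from $\bfC$ and crosses a saddle connection parallel to $\bfC$. This contradicts Lemma \ref{L:dual} \eqref{I:avoid}.
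\end{proof}

\subsection{Two factors joined by three cylinders}

In one situation \eqref{E:count} will fall short by one. The next lemma supplies the missing exponent.

\begin{lem}\label{L:three}
Suppose that there are two factors $\cN_0,\cN_1$, both consisting of connected surfaces. Suppose that $\bfC$ has three cylinders, and that their core curves cut $X$ into two components $X_0\supset R_0$ and $X_1\supset R_1$, each of which is bounded by all three curves. Suppose that each piece in $X_1$ has exactly one pole. Finally, suppose that $\cN_1$ has minimal homological dimension, is not full rank, and has $k(\cN_1)=2r_1-1$. Then
\[ k(\cM)\ge k(\cN_0)+k(\cN_1)+3. \]
\end{lem}
\begin{proof}
Write $k_p=k(\cN_p)$, and suppose that $k(\cM)\le k_0+k_1+2$. Since $q_l\ne1$, one piece in $X_1$ contains all three boundary curves. Let $P$ be its node. Choose $Y_1,Y_1'$ as in Corollary \ref{C:leaf}. Choose an Oseledets generic $Y_0$, and let $Y_0'=g_TY_0$ with $T$ large.

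Stretching $\bfC$ to infinite height turns the two halves of $X(Y,t)$ into closed surfaces $\bar X_0,\bar X_1$. Each has three distinguished points. Let $Q\subset\bar X_1$ be this set of points. Define $\bar X_0',\bar X_1'$ in the same way from $X(Y',t')$. Note that $g=g(\bar X_0)+g(\bar X_1)+2$.

We take three successive limits of subspaces of cohomology, passing to subsequences as needed. The $L^2$ norm of a holomorphic form is determined by its class. So in each limit the forms converge locally uniformly away from the pinched curves, and the limiting forms extend holomorphically. The pinched curves have period zero, so integrals across them converge as well.

\emph{Stretching $\bfC$.} By Lemma \ref{L:transvection} and Proposition \ref{P:common} \eqref{I:lower}, $I(X(Y,t),X(Y',t'))$ contains a subspace of dimension $z(\cM)$ that vanishes on the core curves. This remains true as $\bfC$ is stretched on both surfaces. In the limit we obtain a $z(\cM)$-dimensional space of pairs $(\alpha_0,\alpha_1)$ of holomorphic forms on $\bar X_0\sqcup\bar X_1$. Each pair defines the same class in $H^1(X)$ as a pair on $\bar X_0'\sqcup\bar X_1'$.

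Take $t$ small and $t'$ much smaller. By Lemma \ref{L:semi}, $\alpha_0$ ranges over a space of dimension at most $g(\bar X_0)-k_0$. Impose $\alpha_0=0$. What remains is a space of dimension at least $g(\bar X_1)-k_1$, consisting of forms on $\bar X_1$ that have the same class in $H^1(\bar X_1,Q)$ as a holomorphic form on $\bar X_1'$.

\emph{Letting $t'\to0$.} Let $\bar Z$ be the union of the pieces in $X_1$, closed up in the same way. Since each piece has one pole,
\[ H^1(\bar X_1,Q)=H^1(Y_1)\oplus H^1(\bar Z,Q). \]
The limiting classes come from pairs of holomorphic forms on $Y_1'$ and $\bar Z$. Requiring the second form to vanish imposes at most $g(\bar Z)$ conditions. So we obtain a space of dimension at least $g(Y_1)-k_1=z(\cN_1)$, consisting of forms on $\bar X_1$ whose classes lie in $H^{1,0}(Y_1')\oplus 0$.

\emph{Letting $t\to0$.} These spaces converge to a subspace of $I(Y_1,Y_1')$, which must be all of it for dimension reasons. So there are such forms $\alpha_t$ converging to a form $\alpha$ with $\alpha(P)\ne0$.

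Fix a small disc about $P$ that a primitive of $\alpha$ embeds in $\bC$. Its boundary bounds a subsurface of $\bar X_1$ containing $Q$. On this subsurface $\alpha_t=df_t$, and $f_t$ is constant on $Q$. For small $t$ the function $f_t$ embeds the boundary circle. By the argument principle it is injective on the subsurface. This is impossible, since $Q$ has three points.
\end{proof}

\subsection{Homologous classes}

The following extends the argument of \cite[Section 5]{Ap}.

\begin{lem}\label{L:homologous}
Let $\bfE$ be a homologous class. Suppose that, on every surface to which $\bfE$ persists, every class disjoint from it is homologous. Then $\bfE$ is not bad.
\end{lem}
\begin{proof}
The core curves of $\bfE$ cut $X$ into $|\bfE|$ components, arranged in a cycle. A homologous class disjoint from $\bfE$ lies in just one of them. By Theorem \ref{T:cyl} \eqref{I:stable} and \eqref{I:rigid}, we can arrange that some such class borders every cylinder of $\bfE$. So $|\bfE|\le2$. It remains to show that if $\bfE=\{E,E'\}$, then the two heights are equal.

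Make $\bfE$ horizontal, and perturb so that all horizontal saddle connections are parallel to it in the current subvariety. If the horizontal cylinders do not cover the surface, then there is a non-horizontal cylinder in their complement \cite[Corollary 6]{SW}. Collapse a facet of its class, and repeat.

At each stage the complement of $\bfE$ keeps positive area, since the collapsed cylinders do not cover a neighborhood of any horizontal saddle connection. The boundary periods of each component of the complement of the core curves sum to zero, so $E$ and $E'$ stay on the same component. The limit is prime, and $\sigma_\bfE$ changes periods only on that component, so the limit is connected. The dimension drops at each stage. We therefore reach a surface covered by a single horizontal class $\bfE\cup\bfD$, with $\bfD\ne\emptyset$. The ratio of the heights of $E$ and $E'$ is unchanged, and it stays constant as long as they persist.

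By Theorem \ref{T:cyl} \eqref{I:twist}, $\Im\omega$ is a multiple of $\sigma_\bfE$ in absolute cohomology. So it is exact on the two components of $X-\bfE$. Let $H$ and $H'$ be the lengths of the ranges of its primitives. Then $H+H'>0$. The vector $\sigma_\bfD=\sigma_{\bfE\cup\bfD}-\sigma_\bfE$ is tangent, so we may shear $\bfD$ generically and overcollapse it. At height zero each component is a graph that borders both $E$ and $E'$, and its vertices move vertically with speeds given by the primitive. Both cylinders then lose height at the rate $H+H'$. Since their ratio is constant, their heights are equal.
\end{proof}

\section{Proof of Theorem \ref{T:main}}

Let $\cM$ satisfy Assumption \ref{A:IH}, and suppose that it is not standard. By Proposition \ref{P:rel}, it has no rel. We will show that $k(\cM)\ge2r-1$, which is a contradiction. By Theorem \ref{T:MHD} and Theorem \ref{T:known} \eqref{I:MHD}, some class is not homologous.

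We consider configurations with a distinguished factor $\cN_0$. Which ones are \emph{allowed} depends on the following three cases.
\begin{enumerate}[label=(\Alph*)]
\item $\cM$ is geminal. By Theorem \ref{T:known} \eqref{I:geminal} and Proposition \ref{P:covers}, it is a locus of double covers of a component of a stratum. We allow any non-homologous $\bfC$ and any factor.
\item Some surface has a bad class and a non-homologous class disjoint from it. We allow any non-homologous $\bfC$ and any bad factor.
\item Neither (A) nor (B) holds. We allow any bad $\bfC$ and any factor. By Lemma \ref{L:homologous}, $\bfC$ is not homologous.
\end{enumerate}
Allowed configurations exist in each case. Choose one for which $r_0$ is maximal. Subject to this, choose it so that another factor $\cN_1$, if there is one, has the largest possible rank $r_1$.

\begin{lem}\label{L:two}
There are at most two factors. If there are two, then the core curves of $\bfC$ cut $X$ into subsurfaces $X_0\supset R_0$ and $X_1\supset R_1$. Each core curve lies between $X_0$ and $X_1$, and each component of $X_p$ meets $R_p$.
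\end{lem}
\begin{proof}
Suppose that $\cN_1$ exists. By Lemma \ref{L:merge} and maximality, $\cN_0$ is isolated. By the same lemma, $\cN_1$ is then isolated too. Cut along the core curves, and let $X_p$ be the union of the components that meet $R_p$. The sets $X_0$ and $X_1$ are disjoint, and they meet no other region.

Each of $R_0$ and $R_1$ is adjacent to some face other than itself, and this face must be a boundary component of a cylinder in $\bfC$. Take $Y$ square-tiled. By Theorem \ref{T:cyl} \eqref{I:rigid}, every cylinder of $\bfC$ borders both $R_0$ and $R_1$. So each has one side in $X_0$ and the other in $X_1$, and there are no further components.
\end{proof}

\begin{lem}\label{L:types}
If $\cN_1$ exists, then it consists of connected surfaces and has minimal homological dimension. Each factor $\cN_p$ is of one of the following types:
\begin{enumerate}[label=(\roman*)]
\item its surfaces are disconnected, so that $k(\cN_p)\ge2r_p$;
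\item its surfaces are connected and $k(\cN_p)\ge2r_p-1$;
\item its surfaces are connected, it is full rank, and $r_p\ge2$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that a factor is disconnected or does not have minimal homological dimension. Then its region contains a non-homologous class $\bfC'$ on some $X(Y,t)$. In the disconnected case, this is because primality forces every class in the region to meet all of its components. In case (C) no such $\bfC'$ exists, so every factor is connected and has minimal homological dimension.

In cases (A) and (B), suppose that $\bfC'\subset R_1$. In case (B), choose $Y_0$ to have a bad set. Perturb so that $\bfC'$ defines a configuration. A saddle connection parallel to $\bfC'$ cannot cross $\bfC$, by Lemma \ref{L:dual} \eqref{I:avoid}. It cannot lie in $X_0$, because its period is nonzero on $T_1$. So, apart from zeros, $X_0\cup\bfC$ lies in a single region of the new configuration. The periods of that region include $T_0^*$ and $c$. This gives an allowed configuration with larger $r_0$, a contradiction. The first claim follows.

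By Corollary \ref{C:leaf}, a connected factor of minimal homological dimension has type (ii) or (iii). It remains to consider a connected $\cN_0$ in cases (A) and (B). By \eqref{E:IH}, it suffices to show that it does not have high rank. In case (B) this follows from Lemma \ref{L:highcyl} \eqref{I:pair}, since $\cN_0$ is bad and has no rel. In case (A) the deck involution persists in the limit and preserves each factor, since it acts trivially on $T\cM$. So $Y_0$ is a double cover of a surface of genus at least $r_0$, and its genus is at least $2r_0-1$.
\end{proof}

We now apply \eqref{E:count}.

\medskip\noindent\textbf{Case 1: there is one factor.} Here $r_0=r-1$. Since $\bfC$ is not homologous, $\dim S\ge2$. For types (i) and (ii) this gives $k(\cM)\ge2r_0+1=2r-1$. For type (iii) we have $k(\cN_0)=r_0$, and Lemma \ref{L:full} gives $\dim S\ge r_0+1$. The conclusion is the same.

\medskip\noindent\textbf{Case 2: there are two factors.} Here $r_0+r_1=r-1$. Let $n=|\bfC|$. We have $n\ge3$, because two core curves that separate $X$ are homologous. Let $m_p$ be the number of components of $Y_p$, and set
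\[ \kappa_p:=k(\cN_p)+\sum_{Z_l\subset X_p}\chi_l-m_p+1 . \]
Then \eqref{E:count} reads $k(\cM)\ge\kappa_0+\kappa_1-1$.

Let $V_p$ be the number of components of $X_p$. Let $j_p$ be the first Betti number of the graph in which the pieces of $X_p$ are joined to the components of $Y_p$ along the nodes. Then
\[ \kappa_p=k(\cN_p)+j_p+\tfrac n2-V_p+1 . \]
Each component of $X_p$ has at least two boundary curves, so $V_p\le n/2$. For type (i) this gives $\kappa_p\ge2r_p+1$. For type (iii), Lemma \ref{L:full} gives the same bound. For type (ii) we have $V_p=1$, so $\kappa_p\ge2r_p-1+j_p+n/2$.

If $n\ge4$, it follows that $k(\cM)\ge2r_0+2r_1+1=2r-1$. If $n=3$, then each $\kappa_p$ lies in $\frac12+\mathbb Z$ and is at least $2r_p+\frac12$. We reach the same conclusion unless, for both values of $p$, the factor has type (ii), $k(\cN_p)=2r_p-1$ and $j_p=0$.

Suppose that this last situation occurs. Then each piece in $X_1$ has exactly one pole, and one piece contains all three boundary curves. If $\cN_1$ were full rank, it would consist of tori. By \eqref{E:trivial} these would have only one node, which Lemma \ref{L:full} excludes. So Lemma \ref{L:three} applies, and
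\[ k(\cM)\ge(2r_0-1)+(2r_1-1)+3=2r-1 . \]
This completes the proof of Theorem \ref{T:main}. \qed

\end{document}
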